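\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\def\ep{{\varepsilon}}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{The Bramson correction for sign-changing data:\\ from Fisher-KPP fronts to self-expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\begin{abstract}
We describe the large-time behavior of the solutions of $\partial_t u=\Delta u+u-u^3$ in $\R^N$, $N\geq2$, for localized initial data of arbitrary sign and size. The data may be compactly supported or have a critical tail $a(x/|x|)|x|^ke^{-|x|}$. The unstable state is invaded by a minimal Fisher-KPP wave with a logarithmic delay or advance. The sign and the shift of this wave are given by a continuous amplitude on the sphere, and the front leaves behind it conical sectors filled by the phases $\pm1$. Our main result determines how these sectors are joined. Along any increasing family of data, for all but countably many values of the parameter, the nodal set divided by $\sqrt t$ converges to a single self-expander of the mean curvature flow, in the viscosity sense. As a consequence, all members of the family but at most one converge locally uniformly to $1$ or to $-1$. No symmetry, no regularity of the interfaces and no upper bound on the dimension are assumed. The proof rests on a comparison with rigid motions, which shows that the interfaces of ordered solutions move apart at an algebraic rate.
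\end{abstract}

\section{Introduction}\label{s:intro}

We study, as $t\to+\infty$, the solution $u=u(t,x)$ of
\begin{equation}\label{eq}
\partial_tu=\Delta u+f(u),\quad t>0,\ x\in\R^N,\qquad f(u):=u-u^3,\quad N\geq2,
\end{equation}
when the initial datum is localized and {\it may change sign}. Roughly speaking,
$$
u_0\ \text{ is compactly supported, or }\ u_0(x)\approx a(x/|x|)\,|x|^ke^{-|x|}\ \text{ as }|x|\to+\infty .
$$
For solutions of one sign \eqref{eq} is a Fisher-KPP equation, whereas between $-1$ and $1$ it is the Allen-Cahn equation. Both features survive at large times. A Fisher-KPP front near $|x|=2t$ selects a cone, and the solution in the region $|x|=\mathcal O(\sqrt t)$ follows a self-similar mean curvature flow coming out of that cone.

\medskip

For nonnegative data the picture is well understood. Compactly supported data spread with speed $2$, and the solution tends to $1$ behind the front \cite{KPP}, \cite{AW}. On the line, Bramson \cite{Bra} located the front at $2t-\frac32\ln t+x_\infty+o(1)$ and determined how slower tails modify this position. PDE proofs for steep data were given in \cite{HNRR}, \cite{NRR}. Alfaro, Giletti and Xiao \cite{AGX}, whose work is our starting point, treated the tails $x^ke^{-x}$ by PDE methods. They found the correction $\frac{k-1}2\ln t$ when $k>-2$, and an additional $\ln\ln t$ term when $k=-2$. Zhang \cite{Zha} then reached the precision $o(1)$. In $\R^N$ the delay for compactly supported data is $\frac{N+2}2\ln t$ \cite{Gar}, \cite{Duc}, and Roquejoffre, Rossi and Roussier-Michon \cite{RRR} proved convergence to the minimal wave with a shift depending on the direction. The geometry of the level sets is studied in \cite{LZ}.

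In the physical theory of propagation into unstable states \cite{vS}, however, the initial disturbance has no reason to keep one sign. Avery and Scheel \cite{AS} obtained the Bramson delay without any positivity, in one dimension and for open classes of data close to the front. For an arbitrary disturbance in $\R^N$ a further question arises, which has no counterpart for positive solutions. Different directions may be invaded by different stable states, and one has to find out what is left behind the front.

The walls between the states $\pm1$ are known to move by mean curvature in the singular limit, on bounded intervals of rescaled time \cite{Che}, \cite{ESS}, \cite{Ilm}; see \cite{HLR} for walls generated from the state $0$ by small random data. These results do not give the behavior of a fixed solution as $t\to+\infty$. Indeed the rescaled walls start from a cone, and the flow out of a cone is in general not unique \cite{ES}, \cite{ACI}. It need not even be self-similar, see the discussion in \cite{CDS}. For the mean curvature flow itself, self-similar behavior has been proved for graphs \cite{EH}, under a smallness condition on the entropy of the cone \cite{Guo}, and for one-sided or outermost flows \cite{CCMS}, \cite{CDS}.

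Our goal is to describe both the front and its wake with no restriction of this kind. We write $\Sp$ for the unit sphere and $\hat x:=x/|x|$.

\begin{assumption}[Initial condition]\label{ass}
The function $u_0$ belongs to $L^\infty(\R^N)$, and there are $k\in\R$ and $a\in C(\Sp)$ such that
$$
u_0(x)=\big(a(\hat x)+o(1)\big)\,|x|^ke^{-|x|}\quad\text{ as }|x|\to+\infty .
$$
We set $j:=k+\frac{N+3}2$. Compactly supported data are included by taking $a=0$ and $j<0$.
\end{assumption}

By comparison with the ODE and parabolic estimates, there are $C,K_0>0$ such that
\begin{equation}\label{apriori}
|u(t,x)|\leq1+Ce^{-2t}\ \text{ for }t\geq0,\qquad|\nabla u(t,x)|\leq K_0\ \text{ for }t\geq1 .
\end{equation}

Let $U$ be the minimal traveling wave, that is the decreasing solution of
$$
U''+2U'+f(U)=0,\qquad U(-\infty)=1,\qquad U(z)\sim ze^{-z}\ \text{ as }z\to+\infty .
$$
For $A\neq0$ we put $U_A(z):=\sgn(A)\,U(z-\ln|A|)$, and we put $U_0:=0$. Thus $U_A$ is a wave of speed $2$ with $U_A(z)=(A+o(1))ze^{-z}$, and it is continuous and strictly increasing with respect to $A$. The reference position of the front is
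$$
m(t):=2t+\ln\omega(t),\qquad\omega(t):=t^{-\frac{N+2}2}\times
\begin{cases}1&\text{ if }j<0,\\ \ln t&\text{ if }j=0,\\ t^{j/2}&\text{ if }j>0.\end{cases}
$$
It lags behind $2t$ when $j<N+2$ and is ahead of $2t$ when $j>N+2$. Setting $N=1$ in this formula gives the positions found in \cite{AGX}.

\begin{theorem}[The front]\label{th:front}
Let $u_0$ satisfy Assumption \ref{ass}. There is $\alpha\in C(\Sp)$, called the amplitude of $u_0$, such that for every $L>0$
\begin{equation}\label{front}
\lim_{t\to+\infty}\ \sup_{|x|\geq m(t)-L}\big|u(t,x)-U_{\alpha(\hat x)}(|x|-m(t))\big|=0 .
\end{equation}
For every compact set $\mathcal K\subset\{\alpha\neq0\}$, there is $R>0$ such that \eqref{front} also holds with the supremum taken over $\{|x|\geq R\sqrt t,\ \hat x\in\mathcal K\}$. Moreover:
\begin{enumerate}
\item[(i)] if $j\geq0$, then $\alpha=c_j\,(2^{N+1}\pi)^{-1/2}\,a$, where $c_0=\frac12$ and $c_j=2^{j-1}\Gamma(j/2)$ for $j>0$;
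\item[(ii)] if $j<0$, and $u_0\leq\tilde u_0$ differ on a set of positive measure, then $\alpha<\tilde\alpha$ on $\Sp$;
\item[(iii)] if $\phi$ is bounded and compactly supported, the amplitude $\alpha_\ep$ of $\ep\phi$ satisfies
$$
\frac{\alpha_\ep(\theta)}{\ep\ln(1/\ep)}\to(4\pi)^{-N/2}\int_{\R^N}e^{\theta\cdot x}\phi(x)\,dx\quad\text{ as }\ep\to0^+,\text{ uniformly in }\theta\in\Sp .
$$
\end{enumerate}
\end{theorem}

If $P$ is a polynomial and $\phi=P(-\nabla)\phi_0$, with $\phi_0\geq0$ a radial bump function, the limit in (iii) is a positive multiple of $P(\theta)$. Hence any two disjoint compact sets of directions can be invaded by $1$ and $-1$ respectively, starting from compactly supported data.

\medskip

We turn to the region $|x|=\mathcal O(\sqrt t)$, where the sectors meet. We call $(u_0^s)_{0<s<1}$ an {\it increasing family} if its members satisfy Assumption \ref{ass} with the same $k$, and
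$$
u_0^s\leq u_0^{s'}\ \text{ in }\R^N,\qquad\alpha^s<\alpha^{s'}\ \text{ on }\Sp,\qquad\text{ whenever }s<s' .
$$
By Theorem \ref{th:front}, the second condition only means that the data are distinct when $j<0$, and that $a^s<a^{s'}$ when $j\geq0$. No continuity in $s$ is required. We define
$$
\sigma_\infty(\theta):=\inf\{s\in(0,1):\ \alpha^s(\theta)>0\},\quad\theta\in\Sp,
$$
with the conventions $\inf\emptyset=1$ and $\sup\emptyset=0$. Finally we recall the level set equation of the mean curvature flow \cite{ES}, \cite{CGG},
\begin{equation}\label{mcf}
\partial_t\psi=|\nabla\psi|\,\mathrm{div}\Big(\frac{\nabla\psi}{|\nabla\psi|}\Big).
\end{equation}
When $\sigma(x/\sqrt t)$ solves \eqref{mcf}, the level sets of $\sigma$ are {\it self-expanders}: they satisfy $\vec H=y^\perp/2$ in the viscosity sense. Our main result reads as follows.

\begin{theorem}[The wake]\label{th:wake}
Let $(u_0^s)_{0<s<1}$ be an increasing family, and let $u^s$ be the corresponding solutions. There is a continuous function $\sigma:\R^N\to[0,1]$ with the following properties.
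\begin{enumerate}
\item[(i)] For every $s$, as $t\to+\infty$,
$$
u^s(t,\sqrt t\,y)\to\begin{cases}1&\text{ locally uniformly in }\{\sigma<s\},\\-1&\text{ locally uniformly in }\{\sigma>s\}.\end{cases}
$$
\item[(ii)] The function $\sigma(x/\sqrt t)$ is a viscosity solution of \eqref{mcf} in $(0,+\infty)\times\R^N$.
\item[(iii)] The function $\sigma_\infty$ is continuous, and $\sigma(y)-\sigma_\infty(\hat y)\to0$ as $|y|\to+\infty$.
\item[(iv)] For all but countably many $s$, the self-expander $\Sigma^s:=\{\sigma=s\}$ has zero Lebesgue measure and is the boundary of both $\{\sigma<s\}$ and $\{\sigma>s\}$. For these $s$ we have $\{\sigma_\infty=s\}=\{\alpha^s=0\}$ and, in the local Hausdorff (Kuratowski) sense,
$$
\frac1{\sqrt t}\,\{x:\ u^s(t,x)=0\}\to\Sigma^s\quad\text{ as }t\to+\infty .
$$
\end{enumerate}
\end{theorem}

Looking at (i) near $y=0$, with $s^*:=\sigma(0)$, we obtain the following.

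\begin{corollary}[Sharp threshold]\label{cor}
For every increasing family there is $s^*\in[0,1]$ such that, locally uniformly in $\R^N$, $u^s(t,\cdot)\to-1$ if $s<s^*$ and $u^s(t,\cdot)\to1$ if $s>s^*$.
\end{corollary}

Some comments are in order.
\begin{itemize}
\item After a change of parameter, the theorem applies to $u_0+s\phi$, $s\in\R$, for any bounded compactly supported $u_0$ and $\phi$ with $\phi\geq0$, $\phi\not\equiv0$. In this sense (iv) is the generic behavior of compactly supported solutions. Exceptional values do occur, as $u\equiv0$ shows.
\item The convergence holds as $t\to+\infty$, not only along subsequences. This is so even when the cone over $\{\alpha^s=0\}$ is singular, or bounds several self-expanders.
\item Sharp thresholds are known between extinction and propagation of nonnegative solutions \cite{Zla}, \cite{DM}, \cite{Pol}. Corollary \ref{cor} concerns two stable states of equal depth. It shows that stable nonconstant steady states, such as $\tanh(x_1/\sqrt2)$, can attract at most one member of a family.
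\item We do not study the smoothness of $\Sigma^s$. Nor do we locate the front in the directions where $\alpha$ vanishes: there \eqref{front} only says that it falls infinitely far behind $m(t)$.
\end{itemize}

The proof of \eqref{front} adapts known ideas, namely the Dirichlet problem of \cite{HNRR} and the matching argument of \cite{NRR}, arranged so that the sign of $u$ plays no role. For positive data on the line, the counterpart of Theorem \ref{th:front} (iii) is in \cite{MRR}. The main new ingredients are the separation of ordered solutions (Proposition \ref{prop:gap}) and a sliding argument with respect to dilations (Proposition \ref{prop:mcf}).

\paragraph{Outline of the paper.} Section \ref{s:formal} explains the mechanism through formal computations. The front is located in Section \ref{s:front}. Section \ref{s:mcf} deals with the level set equation. In Section \ref{s:sectors} we build a barrier for \eqref{eq} out of a mean curvature flow, and complete the proof of Theorem \ref{th:front}. The separation of ordered solutions is proved in Section \ref{s:gap}, and Theorem \ref{th:wake} in Section \ref{s:conv}.

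\section{Some formal computations}\label{s:formal}

This section only serves as a guide, and no proof relies on it.

\paragraph{Computations ahead of the front.} In the direction $\theta$, the function $v=e^{\xi\cdot\theta}u(t,2t\theta+\xi)$ solves the heat equation with the absorption $u^2v$. This term is negligible for $\xi\cdot\theta\gg\ln t$, while $v$ itself is negligible for $\xi\cdot\theta\ll-\ln t$. Neither fact depends on the sign of $u$. So $v$ behaves like a Dirichlet solution in a half-space, $v\approx\alpha(\theta)\,\omega(t)\,\xi\cdot\theta$, which is the tail of $U_{\alpha(\theta)}$ placed at $m(t)$.

\paragraph{Computations on the walls.} The distance $w$ between two nearby walls moving by mean curvature satisfies $\partial_tw=\Delta_\Sigma w+|\mathrm{II}|^2w$, where $\mathrm{II}$ is the second fundamental form. Since $(\partial_t-\Delta_\Sigma)|x|^2=-2(N-1)$, the function $(t+|x|^2)/\sqrt t$ is a strict sub-solution. If the two walls are disjoint and their cones meet only at the origin, then $w$ is at least of order $\sqrt t$ on $|x|=R\sqrt t$. It should therefore eventually exceed $c\sqrt t$ everywhere, with $c$ {\it independent of the initial distance}. This leaves room to apply a small parabolic dilation to one wall, after which the same gap is restored. By repetition, all dilations preserve the order, and this forces self-similarity.

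Our barriers compare the walls of \eqref{eq} with a mean curvature flow only up to an error of order $\ln t$. Before using them we must thus prove, on \eqref{eq} itself, that the gap becomes much larger than $\ln t$.

\section{The position of the front}\label{s:front}

Given $\theta\in\Sp$, we write points of $\R^N$ as $\xi=(z,\xi')$ or $\eta=(\zeta,\eta')$, the first coordinate being along $\theta$. The function $v(t,\xi):=e^zu(t,2t\theta+\xi)$ solves
\begin{equation}\label{eq:v}
\partial_tv=\Delta v-u^2v=\Delta v-e^{-2z}v^3 .
\end{equation}
All the estimates of this section are uniform in $\theta$.

\begin{proposition}[Leading edge]\label{prop:edge}
There is $\alpha\in C(\Sp)$, satisfying (i), (ii) and (iii) of Theorem \ref{th:front}, such that as $t\to+\infty$
$$
v(t,\xi)=\big(\alpha(\theta)+o(1)\big)\,z\,\omega(t)\quad\text{ uniformly in }\mathcal Z_t:=\{z\geq t^{1/20},\ |\xi|\leq t^{9/20}\}.
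$$
\end{proposition}

\subsection{Proof of Proposition \ref{prop:edge}}

\paragraph{Step 1: the linear problem.} We have $|v_0(\eta)|\leq C(1+|\eta|)^ke^{\zeta-|\eta|}$. Note that $|\eta|-\zeta\sim|\eta'|^2/(2\zeta)$ for $|\eta'|\ll\zeta$, and that $k+\frac{N-1}2=j-2$. Hence $\int|v_0|\,d\eta'$ is at most $Ce^\zeta$ for $\zeta\leq0$ and at most $C(1+\zeta)^{j-2}$ for $\zeta\geq0$. By the Laplace method,
\begin{equation}\label{laplace}
\int v_0(\zeta,\eta')\,d\eta'=\big((2\pi)^{\frac{N-1}2}a(\theta)+o(1)\big)\zeta^{j-2}\quad\text{ as }\zeta\to+\infty,
\end{equation}
and the integral of $|v_0|$ over $|\eta'|\geq\zeta^{2/3}$ is $o(\zeta^{j-2})$.

Let $P^\ell_t$ be the Dirichlet heat semigroup in $\{z>\ell\}$. The kernel of $P_t^0$ is
$$
G_t(\xi,\eta)=(4\pi t)^{-\frac N2}e^{-\frac{|\xi-\eta|^2}{4t}}\big(1-e^{-z\zeta/t}\big)=:(4\pi t)^{-\frac N2}\,\frac{z\zeta}t\,q_t(\xi,\eta),\qquad0\leq q_t\leq e^{-\frac{|\xi-\eta|^2}{4t}} .
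$$
For $\xi\in\mathcal Z_t$ we have $q_t=e^{-|\eta|^2/4t}+o(1)e^{-|\eta|^2/16t}$, uniformly in $\eta$. When $j\geq0$, the integral $\int_1^{+\infty}\zeta^{j-1}e^{-\zeta^2/4t}d\zeta$ tends to infinity and is equivalent to $c_jt^{\frac{N+2}2}\omega(t)$. So \eqref{laplace} gives, for $\ell=0$,
\begin{equation}\label{linear}
P^\ell_tv_0(\xi)=\big(c_j(2^{N+1}\pi)^{-1/2}a(\theta)+o(1)\big)\,z\,\omega(t)\quad\text{ in }\mathcal Z_t .
\end{equation}
When $j>0$, this remains true for $\ell=\mathcal O(\ln t)$. Indeed $z-\ell\sim z$, and replacing $\zeta_+$ by $(\zeta-\ell)_+$ changes the integral by $\mathcal O\big(\ln t\int_1^{+\infty}\zeta^{j-2}e^{-\zeta^2/16t}d\zeta\big)=o(t^{j/2})$.

\paragraph{Step 2: two upper bounds.} By \eqref{eq:v}, $|v|$ is a sub-solution of the heat equation, and $|v|\leq Ce^z$ by \eqref{apriori}. Thus, for every $L>0$,
\begin{equation}\label{upper}
|v(t,\cdot)|\leq e^{t\Delta}|v_0|\ \text{ in }\R^N,\qquad|v(t,\cdot)|\leq P_t^{-L}|v_0|+Ce^{-L}\ \text{ in }\{z\geq-L\}.
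\end{equation}
Since $|v_0|\leq C(1+|\zeta|)^{k_+}$, where $k_+=\max(k,0)$, the first bound yields
\begin{equation}\label{poly}
|v(t,\xi)|\leq C(1+t+|z|)^{k_+}.
\end{equation}

\paragraph{Step 3: the case $j>0$.} Fix $t$ large and $L=B\ln t$, with $B=3k_++N+2$. On $(0,t]\times\{z>L\}$, the function $v(\tau,\cdot)-P_\tau^Lv_0$ solves the heat equation with zero initial datum and, by \eqref{poly}, with a source $\mathcal O(t^{3k_+-2B})$. By \eqref{upper}, its boundary values are bounded in modulus by $P_\tau^{-L}|v_0|+Ct^{-B}$. The maximum principle gives
$$
|v(t,\cdot)-P^L_tv_0|\leq(P_t^{-L}-P_t^L)|v_0|+Ct^{-B}\quad\text{ in }\{z>L\}.
$$
Now $|u_0|$ satisfies Assumption \ref{ass} with $|a|$ in place of $a$. So \eqref{linear} shows that the right-hand side is $o(z\omega(t))$ in $\mathcal Z_t$. Applying \eqref{linear} to $P_t^Lv_0$ settles this case.

\paragraph{Step 4: the case $j\leq0$.} Here $v(t,\cdot)$ is bounded in $L^1\cap L^\infty$. We use \eqref{upper} with $L=(N+2)\ln t$. Since $\int(\zeta+L)_+e^{-(z-\zeta)^2/4t}|v_0|\,d\eta\leq C\ln t$, we get, for $t\geq2$ and $z\geq0$,
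\begin{equation}\label{small}
|v(t,\xi)|\leq C(1+z)\,t^{-\frac{N+2}2}\ln^2t,\qquad\int|v(t,0,\xi')|\,d\xi'\leq Ct^{-\frac32}\ln^2t .
\end{equation}
For the integral, we used the second bound of \eqref{upper} on $\{|\xi'|\leq t\}$. By the first bound, the remaining part is exponentially small.

Duhamel's formula in $\{z>0\}$ reads
$$
v(t,\xi)=P^0_tv_0(\xi)+\int_0^t\!\!\int\partial_\zeta G_{t-\tau}(\xi,(0,\eta'))\,v(\tau,0,\eta')\,d\eta'd\tau-\int_0^tP^0_{t-\tau}\big(e^{-2\zeta}v^3(\tau,\cdot)\big)(\xi)\,d\tau .
$$
By \eqref{small} and the maximum principle, the times $\tau\geq t/2$ contribute $\mathcal O(t^{-\frac{N+2}2}\ln^2t)$, which is $o(z\omega(t))$ in $\mathcal Z_t$. For $\tau\leq t/2$, divide the kernels $\partial_\zeta G_{t-\tau}|_{\zeta=0}$ and $G_{t-\tau}$ by $(4\pi)^{-N/2}zt^{-\frac{N+2}2}$. The quotients are bounded by $C$ and $C\zeta$, and they converge to $1$ and $\zeta$ locally uniformly in $(\tau,\eta)$, uniformly for $\xi\in\mathcal Z_t$. Moreover $|v|\leq\bar v$, where $\bar v$ comes from the radial datum $C(1+|x|)^ke^{-|x|}$. This function is the same for all $\theta$, is bounded in $L^1\cap L^\infty$, and satisfies \eqref{small}. So dominated convergence applies, uniformly in $\theta$.

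If $j=0$, the last two terms in Duhamel's formula are therefore $\mathcal O(zt^{-\frac{N+2}2})=o(z\omega(t))$, and we conclude by \eqref{linear}. If $j<0$, we obtain the desired expansion with
\begin{equation}\label{alpha}
(4\pi)^{\frac N2}\alpha(\theta)=\int\zeta_+v_0\,d\eta+\int_0^{+\infty}\!\!\!\int v(\tau,0,\eta')\,d\eta'd\tau-\int_0^{+\infty}\!\!\!\int\zeta_+e^{-2\zeta}v^3\,d\eta\,d\tau .
\end{equation}
The same domination shows that $\alpha$ is continuous.

\paragraph{Step 5: properties (ii) and (iii).} In the setting of (ii), $W:=\tilde v-v$ is positive for $t>0$ and solves $\partial_tW=\Delta W-(u^2+u\tilde u+\tilde u^2)W$. By \eqref{small} the coefficient is at most $C(1+t)^{-2}$ in $\{z>0\}$. Hence $W(t,\cdot)\geq cP^0_{t-1}W(1,\cdot)$ there, for some $c>0$, and $\tilde\alpha(\theta)-\alpha(\theta)\geq c(4\pi)^{-N/2}\int\zeta_+W(1,\eta)\,d\eta>0$.

For (iii), let $\Lambda=\ln(1/\ep)$. The translated datum $\ep\phi(\cdot-\Lambda\theta)$ has amplitude $\alpha_\ep(\theta)/\ep$ in the direction $\theta$. Its function $v_0$ is the translate by $\Lambda\theta$ of $e^{\theta\cdot x}\phi$. We apply \eqref{alpha} to this datum. The first term is $\Lambda\int e^{\theta\cdot x}\phi+\mathcal O(1)$. The third is $\mathcal O(1)$, since $\|v(\tau)\|_{L^1}\leq C$ and $\|v(\tau)\|_{L^\infty}\leq C(1+\tau)^{-N/2}$. As in Step 4, the bounds \eqref{upper} give
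$$
\int|v(\tau,0,\eta')|\,d\eta'\leq\begin{cases}C\tau^{-1/2}e^{-\Lambda^2/8\tau}&\text{ if }\tau\leq\Lambda^{3/2},\\C\tau^{-3/2}(\Lambda+\ln\tau)\ln\tau&\text{ if }\tau\geq\Lambda^{3/2},\end{cases}
$$
with $C$ independent of $\ep$. So the second term is $\mathcal O(\Lambda^{1/4}\ln\Lambda)$, and (iii) follows. \qed

\subsection{Matching with the traveling wave}

We now prove \eqref{front}. Fix $\delta\in(0,1)$, and set $A=\alpha(\theta)+\delta$ and $n(t)=\ln\omega(t)$, so that $n'=\mathcal O(1/t)$. In coordinates $y$ with $y_1=y\cdot\theta$, the function
$$
D(t,y):=e^{y_1}\big(u(t,m(t)\theta+y)-U_A(y_1)\big)=\frac{v(t,y+n(t)\theta)}{\omega(t)}-e^{y_1}U_A(y_1)
$$
satisfies
\begin{equation}\label{eq:D}
\partial_tD-\Delta D+n'(D-\partial_{y_1}D)+(u^2+uU_A+U_A^2)D=n'e^{y_1}U_A' .
\end{equation}
For $T$ large and $\ell=T^{1/10}$, we work in the box
$$
T/2\leq t\leq T,\qquad|y_1|\leq\ell,\qquad|y_i|\leq\ell^4\quad(i\geq2).
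$$
There the right-hand side of \eqref{eq:D} is $\mathcal O(T^{-9/10})$, and \eqref{poly} gives $|D|\leq T^B$ for some $B$. On $y_1=-\ell$ we have $D\leq Ce^{-\ell}$. On $y_1=\ell$, Proposition \ref{prop:edge} gives $D=(-\delta+o(1))\ell<0$. Hence $D$ lies below
$$
\overline D:=\cos\Big(\frac{y_1}\ell\Big)\bigg[T^{-1/2}+2T^B\bigg(e^{-\frac{t-T/2}{4\ell^2}}+\sum_{i\geq2}\frac{\cosh(y_i/2\ell)}{\cosh(\ell^3/2)}\bigg)\bigg]
$$
on the parabolic boundary. We have $(\partial_t-\Delta)\overline D\geq\frac3{4\ell^2}\overline D$ and $|\partial_{y_1}\overline D|\leq\overline D$. Since $u^2+uU_A+U_A^2\geq0$, the left-hand side of \eqref{eq:D} evaluated at $\overline D$ is at least $\overline D/(2\ell^2)\geq\frac14T^{-7/10}$. Thus $D\leq\overline D$ in the box, and
$$
u(T,(m(T)+y_1)\theta)\leq U_{\alpha(\theta)+\delta}(y_1)+2T^{-1/2}e^{-y_1}\quad\text{ for }|y_1|\leq T^{1/10}.
$$
The same argument applied to $-u$ gives the corresponding lower bound, with $\alpha(\theta)-\delta$. For $y_1\geq T^{1/10}$, $u$ tends to $0$ uniformly by \eqref{poly}. As $A\mapsto U_A$ is continuous with values in $L^\infty(-L,+\infty)$, letting $\delta\to0$ proves \eqref{front}. \qed

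\section{The level set flow with conical data}\label{s:mcf}

\begin{proposition}[Convergence of the level set flow]\label{prop:mcf}
Let $g\in C(\Sp)$ and $R_0,T>0$. Let $\psi$ be the viscosity solution of \eqref{mcf} for $t\geq T$ with a continuous datum such that $\psi(T,x)=g(\hat x)$ for $|x|\geq R_0\sqrt T$.
\begin{enumerate}
\item[(a)] For each $\ep>0$ there is $R$, depending only on $N,\ep,g,R_0$, such that $|\psi(t,x)-g(\hat x)|\leq\ep$ for $t\geq T$ and $|x|\geq R\sqrt t$.
\item[(b)] As $t\to+\infty$, $\psi(t,\sqrt t\,\cdot)$ converges uniformly in $\R^N$ to a continuous function $\Psi$, and $\Psi(x/\sqrt t)$ solves \eqref{mcf}.
\end{enumerate}
\end{proposition}

\subsection{Weak flows and their thickening}

For a unit vector $n$, let $\Delta_n\varphi:=\Delta\varphi-D^2\varphi(n,n)$. Let $E\subset[T,+\infty)\times\R^N$ be closed, with time slices $E_t$, and let $\nu=\nu(t)\geq0$ be continuous. We call $E$ a {\it weak flow with margin $\nu$} if the following holds. Whenever $\varphi\in C^2$ and $\varphi|_E$ has a local minimum at a point of $E$ with $t>T$, then at this point
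\begin{equation}\label{weak}
\partial_t\varphi+\nu|\nabla\varphi|\leq\Delta_n\varphi
\end{equation}
for some unit vector $n$, which is $\nabla\varphi/|\nabla\varphi|$ if $\nabla\varphi\neq0$. The notion is local. When $\nu=0$ we just say {\it weak flow}; this means that the indicator function of $E$ is a viscosity sub-solution of \eqref{mcf}.

Inequality \eqref{weak} also holds at a point $(t_0,x_0)$ which is a minimum only with respect to the times $t\leq t_0$. To see this, add $|x-x_0|^4+(t-t_0)^2+p(t-t_0)_+^3$ to $\varphi$ and let $p\to+\infty$.

We use the following standard facts. For the first two see \cite{ES}, \cite{CGG}, \cite{Gig}, and for the third see \cite{BG}.
\begin{enumerate}
\item[(F1)] A bounded uniformly continuous datum generates a unique bounded uniformly continuous solution of \eqref{mcf}, and the uniform distance between two such solutions is nonincreasing. A continuous function $\psi$ is a solution if and only if all the sets $\{\psi\leq c\}$ and $\{\psi\geq c\}$ are weak flows. The upper Kuratowski limit of a sequence of weak flows is a weak flow.
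\item[(F2)] Two weak flows in a bounded cylinder which do not meet on its parabolic boundary are disjoint. In particular, by comparison with shrinking balls, a weak flow satisfies
\begin{equation}\label{speed}
\dist(x,E_\tau)\leq\sqrt{2N(t-\tau)}\quad\text{ for }x\in E_t,\ T\leq\tau\leq t .
\end{equation}
\item[(F3)] To check that $E$ is a weak flow, it is enough to consider the test functions with $\nabla\varphi\neq0$, and those with $\nabla\varphi=0$ and $D^2\varphi=0$, at the minimum point.
\end{enumerate}

The next lemma is a rigorous version of the computation on the walls made in Section \ref{s:formal}. The use of balls of variable radius goes back to Caffarelli \cite{Caf}.

\begin{lemma}[Thickening]\label{lem:thick}
Let $E$ be a weak flow and $R\geq1$. Let $\kappa=\kappa(t)$ be smooth, with
$$
0<\kappa\leq\frac1{8R^2},\qquad0\leq t\kappa'\leq\frac\kappa{2(1+R^2)},\qquad\text{ and set }\ \rho(t,x):=\kappa(t)\,\frac{t+|x|^2}{\sqrt t}.
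$$
Then the closed set $E^\rho:=\{(t,x):\dist(x,E_t)\leq\rho(t,x)\}$ is a weak flow with margin $\kappa/(2\sqrt t)$ in the region $\{|x|<R\sqrt t\}$.
\end{lemma}

\begin{proof}
In this region $|\nabla\rho|\leq2\kappa R\leq\frac14$ and, for every unit vector $n$,
\begin{equation}\label{rho}
\partial_t\rho-\Delta_n\rho+\frac{|\nabla\rho|^4}\rho\leq\frac\kappa{\sqrt t}\big(1-2(N-1)+16\kappa^2R^4\big)\leq-\frac{3\kappa}{4\sqrt t}.
\end{equation}
Let $\varphi|_{E^\rho}$ have a local minimum at $(t_0,x_0)$. Pick $y_0=x_0+\rho(t_0,x_0)e_0\in E_{t_0}$ with $|e_0|\leq1$. Suppose that $e(x)$ is a smooth vector field with $|e|\leq1$ and $e(x_0)=e_0$, and that
$$
X(t,x):=x+\rho(t,x)e(x)
$$
is a local diffeomorphism in $x$. Define $\chi$ near $(t_0,y_0)$ by $\varphi(t,x)=\chi(t,X(t,x))$. Since $X(t,x)\in E_t$ implies $x\in E^\rho_t$, the function $\chi|_E$ has a local minimum at $(t_0,y_0)$.

If $\nabla\varphi=0$ and $D^2\varphi=0$, take $e\equiv e_0$. Then $\nabla\chi=0$ and $D^2\chi=0$, so $\partial_t\varphi=\partial_t\chi\leq0$.

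By (F3), it remains to treat the case $\nabla\varphi\neq0$. The set $E^\rho_{t_0}$ contains $\{x:|x-y_0|\leq\rho(t_0,x)\}$. Hence $|e_0|=1$ and, after multiplying $\varphi$ by a positive constant, $\nabla\varphi=e_0+\nabla\rho$. Let $n=\nabla\varphi/|\nabla\varphi|$. The angle $\vartheta$ between $n$ and $e_0$ is acute, and $1-\cos\vartheta\leq\sin^2\vartheta\leq|\nabla\rho|^2$. Choose orthonormal bases $(\tau_i)$ of $n^\perp$ and $(\tau_i')$ of $e_0^\perp$ such that $\tau_i=\tau_i'$ for $i\geq2$ and $\tau_1\cdot\tau_1'=\cos\vartheta$. We take
$$
e(x)=\cos\big(q\,\tau_1\cdot(x-x_0)\big)\,e_0+\sin\big(q\,\tau_1\cdot(x-x_0)\big)\,\tau_1',\qquad q:=\frac{1-\cos\vartheta}{\rho(t_0,x_0)} .
$$
At $(t_0,x_0)$, the matrix $DX=I+e_0\nabla\rho^T+(1-\cos\vartheta)\tau_1'\tau_1^T$ is invertible. Since $\nabla\rho\cdot\tau_i=-e_0\cdot\tau_i$, we have $DX\,\tau_i=\tau_i'$ for all $i$. Also $DX^Te_0=\nabla\varphi$, so that $\nabla\chi=e_0$. The chain rule then gives
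$$
\partial_t\varphi=\partial_t\chi+\partial_t\rho,\qquad\Delta_n\varphi=\Delta_{e_0}\chi+\Delta_n\rho-\rho q^2 .
$$
We know that $\partial_t\chi\leq\Delta_{e_0}\chi$ and $\rho q^2\leq|\nabla\rho|^4/\rho$. By \eqref{rho}, $\partial_t\varphi-\Delta_n\varphi\leq-3\kappa/(4\sqrt t)$. As $|\nabla\varphi|\leq\frac54$, this proves \eqref{weak}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mcf}}

Apply \eqref{speed} to the sets $\{\psi\geq\psi(t,x)\}$ and $\{\psi\leq\psi(t,x)\}$. We see that $\psi(t,x)$ lies between the minimum and the maximum of $\psi(T,\cdot)$ on the closed ball of center $x$ and radius $\sqrt{2Nt}$. This gives (a).

To prove (b), fix $c_1<c_2$. For $\lambda\geq1$, consider the weak flows
$$
F^\lambda:=\{(t,x):\ t\geq T,\ \psi(\lambda t,\sqrt\lambda\,x)\leq c_1\},\qquad F':=\{\psi\geq c_2\}.
$$
By (a) there is $R\geq1$, independent of $\lambda$, such that
\begin{equation}\label{far}
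\dist(x,F^\lambda_t)>\sqrt t\quad\text{ whenever }x\in F'_t,\ |x|\geq R\sqrt t .
\end{equation}
We say that $\lambda$ is {\it good} if $F^\lambda_t\cap F'_t=\emptyset$ for some $t\geq T$. Clearly $\lambda=1$ is good.

\paragraph{Step 1: a universal gap.} We claim that if $\lambda$ is good, then
\begin{equation}\label{univ}
\dist(F^\lambda_t,F'_t)\geq\frac{\sqrt t}{16R^2}\quad\text{ for all large }t .
\end{equation}
Let $t_1$ be a time at which the two sets are disjoint. We apply Lemma \ref{lem:thick} to $E=F^\lambda$, with
$$
\kappa(t)=\frac1{8R^2}\,\frac{t^p}{t^p+\Lambda},\qquad p=\frac1{2(1+R^2)} .
$$
By compactness, for $\Lambda$ large $E^\rho_{t_1}$ does not meet $F'_{t_1}$ in $\{|x|\leq R\sqrt{t_1}\}$. By \eqref{far}, $E^\rho$ and $F'$ do not meet on $|x|=R\sqrt t$, where $\rho\leq\sqrt t$. So they never meet in $\{t\geq t_1,\ |x|\leq R\sqrt t\}$: a first contact would contradict (F2) in a short cylinder. Since $\kappa\to1/(8R^2)$, this and \eqref{far} give \eqref{univ}.

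\paragraph{Step 2: every $\lambda\geq1$ is good.} Choose $\mu_0>1$ such that
$$
(\sqrt{\mu_0}-1)R+\sqrt{2N(\mu_0-1)}<\frac1{16R^2}.
$$
Let $\lambda$ be good and $1\leq\mu\leq\mu_0$. If $x\in F^{\lambda\mu}_t\cap F'_t$, then $|x|\leq R\sqrt t$ by \eqref{far}, and $\sqrt\mu\,x\in F^\lambda_{\mu t}$. By \eqref{speed}, $\dist(x,F^\lambda_t)<\sqrt t/(16R^2)$. For large $t$ this is excluded by \eqref{univ}. Hence $\lambda\mu$ is good. As $\mu_0$ does not depend on $\lambda$, all $\lambda\geq1$ are good.

\paragraph{Step 3: conclusion.} Write $\Psi_t:=\psi(t,\sqrt t\,\cdot)$. We apply Steps 1 and 2 to $\psi$ and to $-\psi$, with $c_1,c_2$ consecutive points of a fine finite grid. First we obtain
\begin{equation}\label{slow}
\|\Psi_{\lambda t}-\Psi_t\|_\infty\to0\quad\text{ as }t\to+\infty,\ \text{ for each }\lambda\geq1 .
\end{equation}
Second, by \eqref{univ} with $\lambda=1$, for each $\ep>0$ there is $c>0$ such that $|\Psi_t(y)-\Psi_t(y')|\leq\ep$ for $|y-y'|<c$ and $t$ large. Together with (a), this shows that some sequence $\Psi_{t_n}$, $t_n\to+\infty$, converges uniformly to a uniformly continuous function $\Psi$.

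By (F1), $\psi(t_nt,\sqrt{t_n}\,x)$ converges uniformly on $[1,+\infty)\times\R^N$ to the solution of \eqref{mcf} which equals $\Psi$ at time $1$. By \eqref{slow}, this solution is $\Psi(x/\sqrt t)$. By scaling, it is a solution for all $t>0$. The uniform convergence just mentioned says that $\sup_{t\geq t_n}\|\Psi_t-\Psi\|_\infty\to0$, which is (b). \qed

\section{The sectors behind the front}\label{s:sectors}

The following estimate, applied to $u$ and to $-u$, and combined with \eqref{apriori} and \eqref{front}, completes the proof of Theorem \ref{th:front}.

\begin{proposition}[Sectors]\label{prop:sector}
Let $\mathcal K\subset\{\alpha<0\}$ be compact. There is $R>0$ such that, for $t$ large,
\begin{equation}\label{sector}
u(t,x)\leq-1+t^{-3}\quad\text{ if }\hat x\in\mathcal K,\ R\sqrt t\leq|x|\leq t/2 .
\end{equation}
Moreover, for every $\eta>0$ there is $L>0$ such that, for $t$ large, $u(t,x)\leq-1+5\eta$ if $\hat x\in\mathcal K$ and $R\sqrt t\leq|x|\leq m(t)-L$.
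\end{proposition}

The proof relies on a barrier which will be used again in Section \ref{s:conv}. It combines the super-solutions of Fife and McLeod \cite{FM} with the distance function method of \cite{ESS}.

\begin{lemma}[Barrier]\label{lem:barrier}
For each $\ep_0\in(0,1)$ there are $\mu>0$ and $K\geq9$ with the following property. Let $\mathcal D=\{t_1\leq t\leq t_2,\ |x|\leq r(t)\}$, with $t_1>0$ and $r$ positive and continuous. Let $\ep$, $M\geq1$ and $\nu\in[0,1]$ be smooth functions of $t$ such that
$$
Ke^{-M}\leq\ep\leq\ep_0,\qquad\ep'\geq-\mu\ep,\qquad M'+K\ep\leq\nu,\qquad u\leq1+\ep/2\ \text{ in }\mathcal D .
$$
Let $E$ be a closed set which is a weak flow with margin $\nu$ in $\{t_1<t\leq t_2,\ |x|<r+2M\}$. Assume that $u\leq-1+\ep$ at every point of the parabolic boundary of $\mathcal D$ where $\dist(x,E_t)<2M$. Then $u\leq-1+2\ep$ in $\mathcal D\cap E$.
\end{lemma}

\begin{proof}
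Let $Q(z)=\tanh(z/\sqrt2)$, so that $Q''+f(Q)=0$ and $Q'=(1-Q^2)/\sqrt2$. The quotient $(f(q)-f(q+\ep))/\ep$ equals $(1-\ep)(2-\ep)$ at $q=-1$ and exceeds $2$ at $q=1$. So for $\mu$ small and all large $K$,
$$
f(Q)-f(Q+\ep)\geq\ep(3\mu-KQ')\quad\text{ on }\R,\text{ for }0<\ep\leq\ep_0 .
$$
Fix a smooth even convex function $J$ with $J(d)=|d|$ for $|d|\geq1$, and set
$$
H(t,d):=Q(J(d)-M(t))+\ep(t).
$$
For $0\leq d\leq1$, the values of $Q'$ and $Q''$ at $J(d)-M$ are $\mathcal O(e^{-M})$. Hence, for all $d\geq0$,
\begin{equation}\label{H}
H_t-H_{dd}+\nu H_d-f(H)\geq(\nu-M'-K\ep)Q'+\ep'+3\mu\ep-Ce^{-M}>0,
\end{equation}
provided $K\geq C/\mu$. Since $K\geq9$, we also have $H>1+\ep/2$ for $d\geq2M$, and $H(t,0)\leq-1+2\ep$. It is thus enough to show that $u<H(t,\dist(x,E_t))$ in $\mathcal D$.

Suppose not. The upper semicontinuous function $e^{-2t}\big(u-H(t,\dist(x,E_t))\big)$ then has a nonnegative maximum on $\mathcal D$, at some $(t_0,x_0)$. There $d_0:=\dist(x_0,E_{t_0})<2M$. Since $H>-1+\ep$, this point is not on the parabolic boundary. Let $w:=u(t_0,x_0)-H(t_0,d_0)\geq0$, and write $x_0=y_0+h_0$ with $y_0\in E_{t_0}$ and $|h_0|=d_0$. As $H$ is nondecreasing in $d\geq0$,
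$$
u(t,y+h)\leq H(t,|h|)+we^{2(t-t_0)}
$$
for $(t,y)\in E$ near $(t_0,y_0)$ with $t\leq t_0$, and $h$ near $h_0$. Equality holds at $(t_0,y_0,h_0)$.

We first vary $h$. This gives $|\nabla u|=H_d$ and, if $\nabla u\neq0$, $D^2u(n,n)\leq H_{dd}$ for $n=\pm\nabla u/|\nabla u|$. If $\nabla u=0$, the same inequality holds for every unit vector $n$. Indeed either $h_0=0$, or $d_0>0$ is a minimum point of $H_d$ and $H_{dd}=0$. In both cases the Hessian of $H(t_0,|h|)$ at $h_0$ is $H_{dd}I$.

We then apply \eqref{weak} to $\varphi(t,y)=H(t,d_0)+we^{2(t-t_0)}-u(t,y+h_0)$, and find
$$
H_t-H_{dd}+\nu H_d+2w\leq\partial_tu-\Delta u=f(H+w)\leq f(H)+w .
$$
This contradicts \eqref{H}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sector}]
Choose $\delta\in(0,\frac1{10})$ such that the closed $6\delta$-neighborhood $\mathcal K'$ of $\mathcal K$ in $\Sp$ lies in $\{\alpha<0\}$. Let $\mu,K$ correspond to $\ep_0=\frac12$. We may assume that $\eta\leq\delta/(8K)$. By \eqref{front} there is $L$ such that, for $t$ large,
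\begin{equation}\label{lateral}
u(t,x)\leq-1+\eta\quad\text{ if }|x|=m(t)-L,\ \hat x\in\mathcal K' .
\end{equation}
Fix $x_1$ with $\hat x_1\in\mathcal K$ and $r_1:=|x_1|$ large. We use Lemma \ref{lem:barrier} with $\nu=0$, $r=m-L$, and
$$
t_1=\frac{r_1}4,\qquad t_2=\frac{\delta^2r_1^2}{2N},\qquad E_t=\{x:|x-x_1|^2\leq\delta^2r_1^2-2(N-1)t\},
$$
$$
\ep(t)=\frac{2\eta}{1+e^{\mu(t-r_1)}}+r_1^{-7},\qquad M(t)=\delta r_1-K\int_{t_1}^t\ep .
$$
Since $\int_{t_1}^{t_2}\ep\leq2\eta r_1+C$, we have $\delta r_1/2\leq M\leq\delta r_1$. In view of \eqref{apriori}, the conditions on $\ep$ and $M$ hold for $r_1$ large.

A point with $\dist(x,E_t)<2M$ satisfies $|x-x_1|<3\delta r_1$. Hence $\hat x\in\mathcal K'$ and $0.7r_1<|x|<1.3r_1$. There is no such point in $\mathcal D$ at time $t_1$. On the lateral boundary such a point has $t\leq r_1$, so that $\ep(t)\geq\eta$ and \eqref{lateral} applies. We conclude that $u(t,x_1)\leq-1+2\ep(t)$ whenever $(t,x_1)\in\mathcal D$.

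With $R=\sqrt{2N}/\delta$, this covers the range $R\sqrt t\leq r_1\leq m(t)-L$ for $t$ large, and there $2\ep(t)\leq5\eta$. If moreover $r_1\leq t/2$, then $2\ep(t)\leq e^{-\mu r_1}+2r_1^{-7}\leq r_1^{-6}\leq t^{-3}$.
\end{proof}

\section{The separation of ordered solutions}\label{s:gap}

We call $(u,\tilde u)$ an {\it ordered pair} if the two data satisfy Assumption \ref{ass} with the same $k$, and if $u_0\leq\tilde u_0$ and $\alpha<\tilde\alpha$ on $\Sp$. Then $u<\tilde u$ for $t>0$.

The closed sets $\{\alpha\geq0\}$ and $\{\tilde\alpha\leq0\}$ are disjoint. We fix a smooth function $g:\Sp\to[0,1]$ equal to $1$ near the first set and to $0$ near the second. By Proposition \ref{prop:sector}, there is $R_0\geq1$ such that, for $t$ large and $R_0\sqrt t\leq|x|\leq t/2$,
\begin{equation}\label{g}
g(\hat x)<1\ \Rightarrow\ u(t,x)\leq-1+t^{-3},\qquad g(\hat x)>0\ \Rightarrow\ \tilde u(t,x)\geq1-t^{-3}.
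\end{equation}
In particular, for $t$ large, $2R_0\sqrt t\leq|x|\leq t/4$ and $|y-x|\leq t^{1/3}$,
\begin{equation}\label{outer}
u(t,y)\leq-1+t^{-3}\quad\text{ or }\quad\tilde u(t,x)\geq1-t^{-3}.
\end{equation}
So the two walls are far apart outside the ball of radius $2R_0\sqrt t$. We now show that they also separate inside this ball, where nothing is known about their shape.

\begin{proposition}[Algebraic separation]\label{prop:gap}
Let $(u,\tilde u)$ be an ordered pair. There are $\gamma\in(0,\frac14)$ and $\eta_1\in(0,\frac12)$ such that, for $t$ large, $|x|\leq t/4$ and $|y-x|\leq t^\gamma$,
$$
u(t,y)\leq-\eta_1\quad\text{ or }\quad\tilde u(t,x)\geq\eta_1 .
$$
\end{proposition}

We write $\mathcal Lv:=\partial_tv-\Delta v-f(v)$. In the proof, all times are so large that $|u|,|\tilde u|\leq2$ and $|\nabla u|\leq K_0$.

\paragraph{Step 1: a deformation producing strict sub-solutions.} Let
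$$
S_\ep(q):=q+\ep\chi(q),\qquad\chi(q):=\tfrac12-q^2 .
$$
This map raises the values near $0$ and lowers those near $\pm1$. On $[-2,2]$ we have $|\chi|\leq\frac72$, and $S_\ep'\geq\frac12$ if $\ep\leq\frac18$. Moreover
$$
\chi'f-f'\chi=-\tfrac12+\tfrac12q^2-q^4\leq-\tfrac7{16}.
$$
For a smooth function $v$ with $|v|\leq2$, and $\ep=\ep(t)$, we compute
$$
\mathcal L\,S_\ep(v)=S_\ep'(v)\,\mathcal Lv+2\ep|\nabla v|^2+\ep'\chi(v)+\ep(\chi'f-f'\chi)(v)+\mathcal O(\ep^2).
$$
Hence there is an absolute constant $\ep_*\in(0,\frac18]$ such that, if $0<\ep\leq\ep_*$ and $|\ep'|\leq\ep/16$, then at any point
\begin{equation}\label{strict}
\mathcal Lv+4\ep|\nabla v|^2\leq0\quad\Longrightarrow\quad\mathcal L\,S_\ep(v)<0 .
\end{equation}
On the other hand, suppose that $S_\ep(v)\leq\tilde u$ near $(t_0,x_0)$ for $t\leq t_0$, with equality at $(t_0,x_0)$. Then $\mathcal L\,S_\ep(v)\geq0$ there. In this situation we say that $S_\ep(v)$ {\it touches} $\tilde u$.

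\paragraph{Step 2: a fixed gap, by translations.} We claim that there are $\beta\in(0,1]$, $\ep_1\in(0,\ep_*]$ and $T_1$ such that
\begin{equation}\label{fixed}
S_\ep(u(t,y))<\tilde u(t,x)\quad\text{ for }t\geq T_1,\ |x|\leq m(t),\ |y-x|\leq\beta,\ 0<\ep\leq\ep_1 .
\end{equation}
By \eqref{front} and $\alpha<\tilde\alpha$, there are $T_1$ and $c>0$ such that $\tilde u-u\geq c$ on $|x|=m(t)$ for $t\geq T_1$. After decreasing $c$, this also holds for $t=T_1$ and $|x|\leq m(T_1)$. Choose $\beta\leq1$ with $4K_0\beta\leq c$, and set $\ep_1=\min\{\ep_*,c/2,\beta/(64K_0)\}$. Given $t_1\geq T_1$ and $0<\bar\ep\leq\ep_1$, we define for $T_1\leq t\leq t_1$
$$
\ep(t)=\bar\ep\,e^{(t-t_1)/16},\qquad b(t)=2\beta-64K_0\,\ep(t)\in[\beta,2\beta].
$$
It suffices to prove that $S_{\ep(t)}(u(t,y))<\tilde u(t,x)$ for such $t$, $|x|\leq m(t)$ and $|y-x|\leq b(t)$.

This holds when $t=T_1$ or $|x|=m(t)$. Suppose that it first fails at $(t_0,x_0,y_0)$, and let $p=\nabla u(t_0,y_0)$. The point $y_0$ maximizes $u(t_0,\cdot)$ on the closed ball of center $x_0$ and radius $b(t_0)$. Thus $p\cdot(y_0-x_0)=b(t_0)|p|$. For
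$$
v(t,x):=u\Big(t,\,x+\frac{b(t)}{b(t_0)}(y_0-x_0)\Big),
$$
the function $S_\ep(v)$ touches $\tilde u$ at $(t_0,x_0)$. But there $\mathcal Lv=b'|p|=-4K_0\ep|p|\leq-4\ep|\nabla v|^2$, which contradicts \eqref{strict}.

\paragraph{Step 3: a growing gap, by rigid motions.} Let $R=2R_0$ and
$$
\ep(t)=t^{-2},\qquad b(t)=\frac\beta2\Big(\frac t{T_2}\Big)^{\gamma_0},
$$
where $\gamma_0\in(0,\frac14]$ is chosen below, depending only on $N$ and $R$, and $T_2$ is large. Let $A$ be an antisymmetric matrix, with Frobenius norm $|A|$, and let $h\in\R^N$. We say that $(A,h)$ is {\it admissible at time $t$} if $R^2t|A|^2+|h|^2\leq b(t)^2$. We claim that
\begin{equation}\label{rigid}
S_{\ep(t)}\big(u(t,e^Ax+h)\big)<\tilde u(t,x)\quad\text{ for }t\geq T_2,\ |x|\leq R\sqrt t,\ (A,h)\text{ admissible}.
\end{equation}

Note that $y=e^Ax+h$ satisfies $|y-x|\leq2b(t)\leq t^{1/3}$. At $t=T_2$, \eqref{rigid} follows from \eqref{fixed}. On $|x|=R\sqrt t$ it follows from \eqref{outer} and \eqref{apriori}, because
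$$
S_\ep(-1+t^{-3})<-1-Ce^{-2t}\qquad\text{ and }\qquad S_\ep(1+Ce^{-2t})<1-t^{-3}.
$$
Suppose that \eqref{rigid} first fails at $(t_0,x_0,A_0,h_0)$. Then $t_0>T_2$ and $|x_0|<\ell:=R\sqrt{t_0}$. Set
$$
b_0=b(t_0),\qquad y_0=e^{A_0}x_0+h_0,\qquad p=\nabla u(t_0,y_0),\qquad\|(A,h)\|^2=\ell^2|A|^2+|h|^2 .
$$
The idea is to let the rigid motion depend on $x$, so as to bend the level sets of $u$ without stretching them. If $p\neq0$, let $n=p/|p|$, and let $\lambda>0$ be fixed below. If $p=0$, let $n$ be any unit vector and $\lambda=0$. With $\xi=x-x_0$, we define
$$
A(x)=A_0+\lambda(n\xi^T-\xi n^T),\qquad h(x)=y_0-e^{A(x)}x_0,\qquad Z(x)=(A(x),h(x)).
$$

Let us check that, near $x_0$, and with $C_1$ depending only on $N$,
\begin{equation}\label{Z}
\|Z(x)\|^2\leq b_0^2+C_1\lambda^2\ell^2|\xi|^2 .
\end{equation}
This is clear if $p=0$. Otherwise consider $\Phi(A,h):=u(t_0,e^Ax_0+h)$. Its maximum over the ball $\|(A,h)\|\leq b_0$ is attained at $Z(x_0)$, and its gradient there is not zero. So this gradient, taken for the scalar product of $\|\cdot\|$, is a positive multiple of $Z(x_0)$. Since $\Phi(Z(x))$ is constant, the vectors $\partial_iZ(x_0)$ are orthogonal to $Z(x_0)$. Furthermore $\|DZ\|\leq C\lambda\ell$, $\|D^2Z\|\leq C\lambda^2\ell$ and $b_0\leq\ell$. Taylor's formula gives \eqref{Z}.

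By \eqref{Z}, the pair $\vartheta(t,x)Z(x)$ is admissible at time $t$, for $t\leq t_0$ and $x$ near $x_0$, if we set
$$
\vartheta(t,x):=\frac{b(t)}{b_0}\Big(1-\frac{C_1\lambda^2\ell^2}{b_0^2}|\xi|^2\Big).
$$
Let $X(t,x):=e^{\vartheta A(x)}x+\vartheta h(x)$ and $v(t,x):=u(t,X(t,x))$. Then $S_\ep(v)$ touches $\tilde u$ at $(t_0,x_0)$.

We now compute at this point, where $\vartheta=1$ and $\nabla\vartheta=0$. With $\vartheta$ frozen at $1$, the map $X$ equals $y_0+e^{A(x)}\xi$. The derivative of $X$ with respect to $\vartheta$ has norm at most $|A_0||x_0|+|h_0|\leq2b_0$. Hence $|\partial_tX|\leq2b'(t_0)$, and $DX=e^{A_0}$ is orthogonal. It follows that
$$
|\nabla v|=|p|,\qquad\mathcal Lv=p\cdot(\partial_tX-\Delta X).
$$
If $p=0$ this already contradicts \eqref{strict}. If $p\neq0$, let $(e_i)$ be the canonical basis. Since $|A_0|\leq b_0/\ell$,
$$
\Delta\big(e^{A(x)}\xi\big)=2\sum_i\partial_i\big(e^{A(x)}\big)e_i=2(N-1)\lambda n+\mathcal O(\lambda b_0/\ell).
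$$
As $N\geq2$ and $b_0/\ell\leq T_2^{-1/4}$, we get for $T_2$ large
$$
n\cdot\Delta X\geq\lambda-2b_0|\Delta\vartheta|=\lambda-\frac{4NC_1\lambda^2\ell^2}{b_0}.
$$
The choice $\lambda=b_0/(8NC_1\ell^2)$ gives $n\cdot\Delta X\geq c_*b_0/\ell^2$, with $c_*=1/(16NC_1)$. We take $\gamma_0=\min\{\frac14,\frac{c_*}{4R^2}\}$. Since $b_0\geq\beta/2$, we obtain for $T_2$ large
$$
\mathcal Lv+4\ep|\nabla v|^2\leq|p|\Big(\frac{2\gamma_0b_0}{t_0}-\frac{c_*b_0}{R^2t_0}+\frac{4K_0}{t_0^2}\Big)\leq0 .
$$
This contradicts \eqref{strict}, and \eqref{rigid} is proved.

We use \eqref{rigid} with $A=0$ for $|x|\leq R\sqrt t$, and \eqref{outer} with \eqref{apriori} for larger $|x|$. With $\gamma=\gamma_0/2$, we find that for $t$ large
\begin{equation}\label{growing}
u(t,y)-4t^{-2}\leq\tilde u(t,x)\quad\text{ if }|x|\leq t/4,\ |y-x|\leq t^\gamma .
\end{equation}

\paragraph{Step 4: conclusion.} Let $u^\circ$ be the solution with datum $(u_0+\tilde u_0)/2$. By Theorem \ref{th:front} (i) and (ii), $(u,u^\circ)$ and $(u^\circ,\tilde u)$ are ordered pairs. Let $\gamma$ be given by \eqref{growing} for the first pair, and $\ep_1$ by \eqref{fixed} for the second. Set $\eta_1=\ep_1/8$.

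Take $t$ large, $|x|\leq t/4$ and $|y-x|\leq t^\gamma$. If $u(t,y)>-\eta_1$, then $u^\circ(t,x)\geq-2\eta_1$, and therefore
$$
\tilde u(t,x)\geq S_{\ep_1}(-2\eta_1)=2\eta_1-32\eta_1^3\geq\eta_1 .
$$
This proves Proposition \ref{prop:gap}. \qed

\section{Convergence to a self-expander}\label{s:conv}

The gap between two ordered solutions is now wide enough to contain, for all later times, a solution of the level set equation.

\begin{proposition}[A self-expander between ordered solutions]\label{prop:between}
Let $(u,\tilde u)$ be an ordered pair. There is a continuous function $\Psi:\R^N\to[0,1]$ such that $\Psi(x/\sqrt t)$ solves \eqref{mcf} and, locally uniformly as $t\to+\infty$,
$$
u(t,\sqrt t\,\cdot)\to-1\ \text{ in }\{\Psi<\tfrac23\},\qquad\tilde u(t,\sqrt t\,\cdot)\to1\ \text{ in }\{\Psi>\tfrac13\}.
$$
\end{proposition}

\begin{proof}
Let $g,R_0,\gamma,\eta_1$ be as in Section \ref{s:gap}, and let $T$ be large. The constants below do not depend on $T$.

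\medskip
\noindent{\bf Step 1: the separating flow.} Define
$$
Y:=\{x:\ |x|\leq T/4,\ \tilde u(T,x)<\eta_1\},\qquad\psi_1:=\min\{1,\,T^{-\gamma}\dist(\cdot,Y)\},
$$
with $\psi_1=1$ if $Y$ is empty. Let $\zeta:\R^N\to[0,1]$ be equal to $1$ for $|x|\leq R_0\sqrt T$ and to $0$ for $|x|\geq2R_0\sqrt T$, with $|\nabla\zeta|\leq CT^{-1/2}$. Let $\psi$ solve \eqref{mcf} for $t\geq T$, with
$$
\psi(T,x)=\zeta(x)\psi_1(x)+(1-\zeta(x))\,g(\hat x).
$$
This datum takes values in $[0,1]$ and has Lipschitz constant at most $CT^{-\gamma}$. By Proposition \ref{prop:gap} and \eqref{g}, for $|x|\leq T/4$,
\begin{equation}\label{start}
\psi(T,x)<1\ \Rightarrow\ u(T,x)\leq-\eta_1,\qquad\psi(T,x)>0\ \Rightarrow\ \tilde u(T,x)\geq\eta_1 .
\end{equation}
Let $\Psi$ be the limit given by Proposition \ref{prop:mcf} (b). By part (a) there is $R\geq R_0$, independent of $T$, such that
\begin{equation}\label{side}
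|\psi(t,y)-g(\hat x)|<\tfrac13\quad\text{ for }t\geq T,\ |x|\geq R\sqrt t,\ |y-x|\leq\sqrt t .
\end{equation}

\medskip
\noindent{\bf Step 2: comparison for all times.} Let $E=\{\psi\leq\frac23\}$. We thicken it by Lemma \ref{lem:thick}, with $2R$ in place of $R$ and with the constant $\kappa=T^{(\gamma-1)/2}$. In $\{|x|<2R\sqrt t\}$, the set $E^\rho$ has margin $\kappa/(2\sqrt t)\geq3/t$. We apply Lemma \ref{lem:barrier} to $E^\rho$, with $\ep_0=1-\eta_1/2$, $t_1=T$, any $t_2>T$, and
$$
r(t)=R\sqrt t,\qquad\nu(t)=\frac3t,\qquad\ep(t)=(1-\eta_1)e^{-\mu(t-T)}+t^{-2},\qquad M(t)=3\ln t-K\int_T^t\ep .
$$
Since $3\ln t-C\leq M\leq3\ln t$, the conditions on $\ep$ and $M$ hold for $T$ large, and $r+2M\leq2R\sqrt t$.

It remains to check the boundary condition. If $|x|\leq R\sqrt t$ and $\dist(x,E^\rho_t)<2M$, then
$$
\dist(x,E_t)\leq6\ln t+(1+4R^2)\kappa\sqrt t .
$$
At $t=T$ the right-hand side is $\mathcal O(T^{\gamma/2})$. So $\psi(T,x)\leq\frac23+CT^{-\gamma/2}<1$, and \eqref{start} gives $u(T,x)\leq-1+\ep(T)$. For all $t\geq T$ the right-hand side is at most $\sqrt t$. So if $|x|=R\sqrt t$, then $g(\hat x)<1$ by \eqref{side}, and $u(t,x)\leq-1+\ep(t)$ by \eqref{g}.

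Lemma \ref{lem:barrier} now yields $u(t,x)\leq-1+2\ep(t)$ for $x\in E_t$ with $|x|\leq R\sqrt t$. By \eqref{side} and \eqref{g}, the same holds for $x\in E_t$ with $R\sqrt t\leq|x|\leq t/2$. A compact subset of $\{\Psi<\frac23\}$ is contained in $E_t/\sqrt t$ for large $t$, and $\ep(t)\to0$. With \eqref{apriori}, this proves the statement on $u$. The statement on $\tilde u$ follows by the same argument applied to $-\tilde u$ and $1-\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:wake}]
Let $\Omega_s^\pm$ be the largest open set in which $u^s(t,\sqrt t\,\cdot)\to\pm1$ locally uniformly. These two sets are disjoint. By comparison and \eqref{apriori}, $\Omega^+_s$ increases and $\Omega^-_s$ decreases with $s$. Proposition \ref{prop:between} shows that
$$
\Omega^-_s\cup\Omega^+_{s'}=\R^N\quad\text{ whenever }s<s' .
$$
Consequently we may define
$$
\sigma(y):=\inf\{s:\ y\in\Omega^+_s\}=\sup\{s:\ y\in\Omega^-_s\}.
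$$
The first expression is upper semicontinuous and the second is lower semicontinuous. Hence $\sigma$ is continuous, and (i) holds.

To prove (ii), let $c\in[0,1)$ and choose $c<s_n<s_n'$ with $s_n'\to c$. Let $\Psi_n$ be given by Proposition \ref{prop:between} for the pair $(u^{s_n},u^{s_n'})$. We have $\{\Psi_n<\frac12\}\subset\Omega^-_{s_n}$ and $\{\Psi_n\geq\frac12\}\subset\Omega^+_{s_n'}$, so that
$$
\{\sigma\leq c\}\subset\{\Psi_n\geq\tfrac12\}\subset\{\sigma\leq s_n'\}.
$$
Thus $\{(t,x):\sigma(x/\sqrt t)\leq c\}$ is the limit of the weak flows $\{(t,x):\Psi_n(x/\sqrt t)\geq\frac12\}$, and it is a weak flow by (F1). The other values of $c$ are trivial, and the sets $\{\sigma\geq c\}$ are treated symmetrically. By (F1) again, (ii) follows.

Since $s\mapsto\alpha^s(\theta)$ is strictly increasing, we also have $\sigma_\infty(\theta)=\sup\{s:\alpha^s(\theta)<0\}$. As above, $\sigma_\infty$ is continuous. If $\sigma_\infty(\theta)<s<1$, then $\alpha^s>0$ on a compact neighborhood $\mathcal K$ of $\theta$. By Proposition \ref{prop:sector}, $\sigma(y)\leq s$ for $\hat y\in\mathcal K$ and $|y|$ large. The symmetric statement holds if $0<s<\sigma_\infty(\theta)$. The compactness of $\Sp$ gives (iii).

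Finally, only countably many level sets of $\sigma$ have positive measure. Likewise $\sigma$ and $\sigma_\infty$ have only countably many local extremal values, since each of them is the maximum or the minimum over a member of a countable base of open sets. Let $s$ be none of these values. Then every neighborhood of a point of $\Sigma^s$ meets both $\{\sigma<s\}$ and $\{\sigma>s\}$, so $\Sigma^s$ is their common boundary. By (i), every open ball meeting $\Sigma^s$ contains a zero of $u^s(t,\sqrt t\,\cdot)$ for all large $t$, while a compact set disjoint from $\Sigma^s$ eventually contains none. This is the convergence of the nodal sets.

In the same way, a direction with $\sigma_\infty(\theta)=s$ is a limit of directions where $\alpha^s>0$ and of directions where $\alpha^s<0$. Hence $\alpha^s(\theta)=0$. The converse follows from the strict monotonicity of $s\mapsto\alpha^s(\theta)$. This proves (iv).
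\end{proof}

\end{document}
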